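\documentclass[12pt]{article}
\usepackage{mathtools,amssymb,amsthm}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{definition}{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Gordon's theorem in higher dimensions: failure of the exponential condition and the sharp exponent in the plane}
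\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A one-dimensional Schr\"odinger operator has no eigenvalues if its potential repeats itself, for arbitrarily large periods $q$, up to an error $e^{-Cq}$ with $C$ large enough. We show that this is false in every dimension $d\ge2$, on the lattice and in the continuum: there are smooth quasiperiodic potentials that repeat themselves up to an error $\exp(-q^2/\log^2q)$ and have an eigenvalue. Hence the exponent $2$ in the theorem of Gordon and Nemirovski for $\Z^2$ is optimal. We also prove Gordon theorems in $\R^d$. In $\R^2$ an error $\exp(-q^2\log^3q)$ in a weak seminorm excludes eigenvalues, so the critical exponent is $2$ there as well.

MSC2020: 35J10, 35P05, 47B39, 81Q10

Key words: Schr\"odinger operators, eigenvalue problem, Gordon condition, quasiperiodic potential
\end{abstract}

\section{Introduction}

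We consider operators
\[
  H=-\Delta+V
\]
on $\R^d$ or $\Z^d$ whose bounded real potential nearly repeats itself: there are arbitrarily large $q$ for which all the differences $V-V(\cdot+qe_j)$, $j=1,\dots,d$, are very small. The question is how small they have to be in order to exclude eigenvalues.

For $d=1$ the answer goes back to Gordon \cite{Gor76}: an error $e^{-Cq}$ with a sufficiently large $C$ is enough. The main application is to quasiperiodic potentials with Liouville frequencies \cite{AS82}. The result was extended to locally integrable potentials in \cite{DS00}. Seifert and Vogt \cite{SV14} treated measures, replaced the norm by a weak seminorm of Wasserstein type, and showed by an example that their condition is sharp. For the almost Mathieu operator the exponential scale marks the transition to localization \cite{AYZ17,JL18}.

Much less is known for $d\ge2$. After work of Damanik \cite{Dam04} and Gordon \cite{Gor15}, Gordon and Nemirovski \cite{GN17} proved that on $\Z^d$ there are no eigenvalues if $V$ can be approximated by $q$-periodic potentials, on cubes of side $Cq^d$, up to an error $e^{-Cq^d}$. In particular, for H\"older continuous $f$ on the torus, the potential $f(\alpha x)$ has no eigenvalues if $\dist(q\alpha,\Z)\le e^{-Cq^d}$ for infinitely many $q$. See \cite{HY18} for applications to rough potentials. Thus the period in Gordon's condition is replaced by the volume of the period cell, which is a far stronger requirement. As far as we know, it has been open whether any strengthening of the one-dimensional condition is needed, and no criterion with an explicit rate has been available in $\R^d$. (The absence of eigenvalues proved in \cite{Shi21} has a different origin.)

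Our main result is that Gordon's exponential condition does not suffice in any dimension $d\ge2$. In Theorem~\ref{thm:main} we construct an irrational number $\alpha$ with
\begin{equation}\label{eq:alpha}
  \dist(q\alpha,\Z)\le\exp(-q^2/\log^2q)\qquad\text{for infinitely many }q\in\N
\end{equation}
and smooth periodic functions $f$ such that
\[
  -\Delta+f(\alpha x)\ \text{ on }\Z^d\qquad\text{and}\qquad-\Delta+f(x,\alpha x)\ \text{ on }\R^d
\]
have an eigenvalue. We also obtain limit-periodic examples with the same rate. In particular, the exponent in the Gordon--Nemirovski theorem is optimal on $\Z^2$.

The second result is a Gordon theorem for the continuum, with the error measured in the seminorm of \cite{SV14}. In $\R^2$ an error $\exp(-q^2\log^3q)$ excludes eigenvalues (Theorem~\ref{thm:plane}), and in $\R^d$ an error $\exp(-q^{2d}\log^3q)$ does (Theorem~\ref{thm:alld}). So in the plane the rate is determined up to logarithms. For $d\ge3$ we do not determine the critical exponent; it is at least $2$, and at most $d$ on the lattice and $2d$ in the continuum.

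\medskip

The idea behind the examples is a count of parameters. An isolated band of a $q$-periodic operator is described by tunnelling amplitudes between the cells $0$ and $qn$, of natural size $e^{-cq|n|}$. A cell contains about $q^d$ values of the potential, as many as there are $n\in\Z^d$ with $|n|\le q$. If all these amplitudes can be made to vanish, the width of the band is of order $e^{-cq^2}$. We achieve this by attaching to each cell a thin tree of ``wires'' of length about $q^2$. Any two trees whose roots are at distance at most $cq^2$ meet on a shortest path between the roots, and a coupling at the meeting point controls their amplitude. Such trees fit into the available space only if $d\ge2$. The resulting flat band can again be steered at will, so the construction can be repeated on a larger scale.

Several tools are borrowed. The graph modifications in Section~\ref{sec:base} are linear versions of the gadgets of Oliveira and Terhal \cite{OT08}. The sliding bump functions in Section~\ref{sec:step} are modelled on Rieffel's projections \cite{Rie81}. The proof of Theorem~\ref{thm:plane} combines a dimension count in the spirit of \cite{BK13,GN17} with the unique continuation theorem of Logunov, Malinnikova, Nadirashvili and Nazarov \cite{LMNN}. Theorem~\ref{thm:alld} rests on a quantitative form of Thomas' argument \cite{Tho73}.

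\smallskip

\textit{Notation.} We write $\T=\R/\Z$, and $|x|_p$ for the $p$-norm of a vector. $B(x,R)$ is an open Euclidean ball. On $\Z^d$ we put $\Delta u(x)=\sum_{|y-x|_1=1}(u(y)-u(x))$, and $\delta_x$ is the unit vector at $x$. A potential is called $q$-periodic if it is invariant under $q\Z^d$.

Section~2 introduces the seminorms, and Section~3 contains the estimates on solutions. The two Gordon theorems are proved in Section~4. The remaining sections are independent of these. Section~5 sets up norms and reductions of matrices, Section~6 shows that every matrix of bounded range can be approximately realized by a potential, and Section~7 carries out the passage from one scale to the next. The examples are completed in Section~8.

\section{Seminorms on potentials}

We use the $d$-dimensional version of the seminorms from \cite{SV14}.

\begin{definition}
For $W\in L_\infty(\R^d)$ and $\Omega\subseteq\R^d$ let
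\[
  \norm{W}_\Omega:=\sup\Bigl\{\Bigl|\int W\varphi\Bigr|;\ \spt\varphi\subseteq\Omega,\ \diam\spt\varphi\le2,\ \norm{\nabla\varphi}_\infty\le1\Bigr\}.
\]
\end{definition}

\begin{remark}\label{rem:weak}
Clearly $\norm W_\Omega\le C\norm W_\infty$. Moving the translation onto $\varphi$ one sees that $\norm{W-W(\cdot+h)}_{\R^d}\le C|h|_2\norm W_\infty$, without any regularity of $W$.
\end{remark}

\begin{lemma}\label{lem:weak}
Let $R\ge1$, $\norm W_\infty\le M$ and $\norm W_{B(0,R+1)}\le\eps\le1$. Let $\psi$ be supported in $B(0,R)$, with $\norm\psi_\infty+\norm{\nabla\psi}_\infty\le M$. Then
\[
  \Bigl|\int W\psi\varphi\Bigr|\le CR^d\eps^{1/(d+1)}\norm\varphi_{H^1(B(0,R))}
\]
for all $\varphi\in H^1(B(0,R))$, where $C$ depends only on $d$ and $M$.
\end{lemma}

\begin{proof}
Let $\varphi$ have norm $1$, put $v=\psi\varphi$, and let $v_h$ be the mollification of $v$ at scale $h\le1$. Then $\norm{v-v_h}_1\le CR^{d/2}h$ and $\norm{v_h}_\infty+\norm{\nabla v_h}_\infty\le Ch^{-d/2}$. A partition of unity splits $v_h$ into $CR^d$ pieces with supports of diameter at most $2$. Hence $|\int Wv|\le CR^d(h+h^{-d/2}\eps)$. Choose $h=\eps^{1/(d+1)}$.
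\end{proof}

\section{Estimates on solutions}

In this section $W$ is real and $|W|\le M$. Constants depend only on $d$ and $M$. We need two known results on the equation $-\Delta v+Wv=0$ in the plane. The first is stated in \cite{LMNN} for $M=1$; the general case follows by scaling.

\begin{theorem}[{\cite[Theorem~2.2]{LMNN}}]\label{thm:LMNN}
Let $v$ be a real solution in $B(0,R)\subseteq\R^2$, $R>2$, and assume $\sup_{B(0,R)}|v|\le e^N\sup_{B(0,R/2)}|v|$. Then
\[
  \sup_{B(0,\rho)}|v|\ge(\rho/R)^{C(R\log^{1/2}R+N)}\sup_{B(0,R)}|v|\qquad(0<\rho<R/4).
\]
\end{theorem}

The second is due to Bers and Hartman--Wintner. A solution that is $O(|x|_2^j)$ at the origin equals a homogeneous harmonic polynomial of degree $j$, up to $O(|x|_2^{j+1})$. This has the following consequence.

\begin{lemma}[{see \cite[Lemma~3.2]{BK13}}]\label{lem:Bers}
In the space of $H^2$-solutions on a disc centred at $0\in\R^2$, those that are $O(|x|_2^k)$ at the origin form a subspace of codimension at most $2k-1$.
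\end{lemma}

The next result allows us to turn approximate solutions into exact ones. The proof is a Wegner type argument.

\begin{proposition}\label{prop:solve}
Let $R\ge2$ and $\T_R=\R^2/(10R\Z)^2$. Let $H_t=-\Delta+W_t$ on $\T_R$, where $W_t=W$ on $B(0,3R)$ and $W_t=t$ elsewhere. Then there is $t\in[0,1]$ such that $H_t$ is invertible and
\[
  \norm{H_t^{-1}g}_2\le\exp(CR\log^{3/2}R)\norm g_{H^{-1}(\T_R)}\qquad(g\in L_2(\T_R)).
\]
\end{proposition}

\begin{proof}
Let $v$ be a real eigenfunction of $H_t$ with eigenvalue in $[-1,1]$, regarded as a periodic function on $\R^2$. Let $x_0=(5R,0)$. Since $B(x_0,10R)$ contains a period cell, Theorem~\ref{thm:LMNN} applies in $B(x_0,20R)$ with $N=0$ and $\rho=1$. Together with the local bound $\sup_{B(x_0,1)}|v|\le C\norm v_{L_2(B(x_0,2))}$ it gives
\[
  \int_{B(x_0,2)}|v|^2\ge\eta\int_{\T_R}|v|^2,\qquad\eta:=\exp(-CR\log^{3/2}R).
\]
The same then holds for complex eigenfunctions.

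The eigenvalues of $H_t$ can be arranged in analytic branches $\lambda_j(t)$, and $\lambda_j'(t)$ is the mass of a normalized eigenfunction outside $B(0,3R)$. So the branches are nondecreasing, and $\lambda_j'\ge\eta$ wherever $|\lambda_j|\le1$. Only branches with $\lambda_j(0)\le1$ can meet $[-1,1]$, and there are at most $CR^2$ of them. For $\eta'<1$, the set of $t$ with $\dist(0,\sigma(H_t))<\eta'$ therefore has measure at most $CR^2\eta'/\eta$. This is less than $1$ if $\eta'$ is a small multiple of $\eta/R^2$. For $t$ outside this set the assertion follows from the spectral theorem.
\end{proof}

In arbitrary dimension we have the following estimate for periodic operators. If $W$ is $q$-periodic, let $H(k)=(-i\nabla+k)^2+W$ on $\R^d/q\Z^d$ be the Floquet operators.

\begin{proposition}\label{prop:Thomas}
Let $W$ be $q$-periodic, with $q$ large. Then
\[
  \norm{H(k)^{-1}}\le\exp(Cq^{2d}\log^2q)
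\]
for all $k$ in a subset of $[-\pi/q,\pi/q]^d$ of at least half the total measure.
\end{proposition}

\begin{proof}
Fix $k_2,\dots,k_d$, and let $k_1=\zeta$ be complex. Put $\tau=(M+1)q$ and $\zeta_0=\pi/q+i\tau$. The free operator has the eigenvalues $\sum_j(\xi_j+k_j)^2$, $\xi\in\frac{2\pi}q\Z^d$. At $\zeta_0$ their imaginary parts have modulus at least $2\pi\tau/q$, so $\norm{H(k)^{-1}}\le1$ there.

Let $\Pi$ be the projection onto the frequencies $|\xi|_2\le30\tau$. Its rank is $n\le Cq^{2d}$. If $|\zeta-\zeta_0|\le11\tau$, the free eigenvalues with $|\xi|_2>30\tau$ have real part at least $M+1$. Thus the compression of $H(k)$ to the range of $1-\Pi$ has an inverse of norm at most $1$. The Schur complement $S(\zeta)$ on the range of $\Pi$ is holomorphic in this disc, and $\norm{S(\zeta)}\le C\tau^2$. Since $S(\zeta_0)^{-1}$ is a compression of $H(k)^{-1}$, we have $|\det S(\zeta_0)|\ge1$.

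We use Cartan's estimate \cite[Ch.~I, Theorem~11]{Lev80}: if $F$ is holomorphic for $|z|\le2e\rho$, $F(0)=1$ and $0<\eta<1$, then $\log|F(z)|\ge-(2+\log\frac{3e}{2\eta})\log\max|F|$ for all $|z|\le\rho$ outside discs whose radii have sum at most $4\eta\rho$. Take $F(z)=\det S(\zeta_0+z)/\det S(\zeta_0)$, $\rho=2\tau$ and $8\eta\rho=\pi/q$. We obtain $\log|\det S(\zeta)|\ge-Cn\log^2q$ on at least half of $[-\pi/q,\pi/q]$. Finally, $\norm{S^{-1}}\le\norm S^{n-1}/|\det S|$ and $\norm{H(k)^{-1}}\le C(1+\norm{S^{-1}})$.
\end{proof}

\section{Gordon's theorem in higher dimensions}

In both of the following proofs we assume that $Hu=Eu$ with a real function $u$, $\norm u_2=1$, and we put $W=V-E$. By elliptic regularity, $u$ and $\nabla u$ are bounded. Constants may depend on $V$, $E$ and $u$, but not on $q$.

\begin{theorem}\label{thm:plane}
Let $V\in L_\infty(\R^2)$ be real, and let $c>0$. Assume that there are arbitrarily large $q$ with
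\[
  \norm{V-V(\cdot+qe_j)}_{B(0,q^2\log q)}\le\exp(-cq^2\log^3q)\qquad(j=1,2).
\]
Then $H$ has no eigenvalues.
\end{theorem}

\begin{proof}
Let $q$ be large and as in the assumption, and denote the right-hand side by $\eps$. Put
\[
  R=q^2\log^{3/4}q,\qquad I=\{n\in\Z^2;\ |n|_1\le R/(4q)\},\qquad u_n=u(\cdot-qn).
\]

(i) We first replace the $u_n$ by exact solutions. We have $(-\Delta+W)u_n=(V-V(\cdot-qn))u_n$, and a telescoping sum gives $\norm{V-V(\cdot-qn)}_{B(0,3R+1)}\le R\eps$ for $n\in I$. Let $\chi$ be a cutoff function that equals $1$ on $B(0,2R)$ and is supported in $B(0,3R)$. By Lemma~\ref{lem:weak}, the function $g_n=\chi\cdot(V-V(\cdot-qn))u_n$ has norm at most $CR^3\eps^{1/3}$ in $H^{-1}(\T_R)$. Let $v_n=H_t^{-1}g_n$, with $t$ from Proposition~\ref{prop:solve}. Since $R\log^{3/2}R\le Cq^2\log^{9/4}q$, we have $\norm{v_n}_2\le R^{-2}$. The functions $u_n-v_n$ are real solutions of $-\Delta v+Wv=0$ in $B(0,2R)$.

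(ii) Next we show that many linear combinations of them are not small. Fix $\rho$ such that the restriction $g$ of $u$ to $B(0,\rho)$ has norm at least $1/2$, and let $a_n=\int g(\cdot-qn)u$. Then $a_0=\norm g_2^2$, and
\[
  \sum_{n\ne0}a_n^2\le\int_{|x|_2\ge q-\rho}u^2\to0\qquad(q\to\infty).
\]
The matrix $\Gamma=(a_{n-n'})_{n,n'\in I}$ thus differs from $a_0$ times the identity by a matrix whose squared Hilbert--Schmidt norm is $o(\#I)$. Hence $|\Gamma b|_2\ge a_0|b|_2/2$ for all $b$ in a subspace $Y\subseteq\R^I$ of dimension at least $\#I/2$. Now $(\Gamma b)_n=\int g(\cdot-qn)\sum_{n'}b_{n'}u_{n'}$, and the functions $g(\cdot-qn)$ have disjoint supports in $B(0,R/2)$. So the norm of $\sum b_nu_n$ in $L_2(B(0,R/2))$ is at least $|b|_2/4$ for $b\in Y$.

For a unit vector $b\in Y$ let $v=\sum b_n(u_n-v_n)$. It follows that
\[
  \sup_{B(0,R/2)}|v|\ge\frac1{CR},\qquad\sup_{B(0,R)}|v|\le C\norm v_{L_2(B(0,2R))}\le CR.
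\]

(iii) By Lemma~\ref{lem:Bers} we can choose $b$ such that $v=O(|x|_2^k)$ at the origin, where $k=\lfloor\#I/4\rfloor$. By (ii), Theorem~\ref{thm:LMNN} applies with $N=C\log R$ and gives $k\le CR\log^{1/2}R$. As $k\ge R^2/(Cq^2)$, we obtain $\log^{3/4}q\le C\log^{1/2}q$, which is false for large $q$.
\end{proof}

\begin{theorem}\label{thm:alld}
Let $V\in L_\infty(\R^d)$ be real, and let $c>0$. Assume that there are arbitrarily large $q$ with
\[
  \norm{V-V(\cdot+qe_j)}_{\R^d}\le\exp(-cq^{2d}\log^3q)\qquad(j=1,\dots,d).
\]
Then $H$ has no eigenvalues.
\end{theorem}

\begin{proof}
Denote the right-hand side by $\eps$, and define $R$ by $R^{(2d+2)^2}=1/\eps$. Choose $\psi\ge0$, supported in $[-q,q]^d$, with $\norm{\nabla\psi}_\infty\le C$ and $\sum_n\psi(\cdot-qn)=1$. The potential $W_q=\sum_n(\psi W)(\cdot-qn)$ is $q$-periodic and bounded by $\norm W_\infty$, and
\[
  W-W_q=\sum_n\psi(\cdot-qn)\bigl(V-V(\cdot-qn)\bigr).
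\]
Let $v=\chi(\cdot/R)u$, where $\chi$ is a fixed smooth cutoff function equal to $1$ near the origin. At most $CR^d$ terms of the sum meet $\spt v$. Applying Lemma~\ref{lem:weak} to each of them we get
\[
  \norm{(-\Delta+W_q)v}_{H^{-1}}\le C/R+CR^{2d}(R\eps)^{1/(d+1)}\le C/R.
\]

Let $1/\eta$ be the bound in Proposition~\ref{prop:Thomas}, and let $P$ be the spectral projection of $-\Delta+W_q$ for $(-\eta,\eta)$. Then $\norm{(1-P)v}_2\le C/(\eta R)\to0$ as $q\to\infty$. Let $u_0$ be the restriction of $u$ to $[-q/2,q/2)^d$. All Floquet components of $u_0$ have the same norm, and at least half of the fibres of $P$ vanish. Hence $\norm{Pu_0}_2^2\le1/2$. Since $v\to u$ and $u_0\to u$ in $L_2$, this is a contradiction.
\end{proof}

\begin{example}\label{ex:qp}
Let $V(x)=f(x,\alpha x)$ with a real function $f$ on $\T^d\times\T^d$. Assume that $f$ is H\"older continuous, or that $f(\xi,\xi')=f_1(\xi)+f_2(\xi')$ with bounded measurable $f_1,f_2$. By Remark~\ref{rem:weak}, the seminorm $\norm{V-V(\cdot+qe_j)}_{\R^d}$ is bounded by a constant times a positive power of $\dist(q\alpha,\Z)$, for $q\in\N$. So there are no eigenvalues if $\dist(q\alpha,\Z)\le\exp(-q^{2d}\log^3q)$ for infinitely many $q$. For $d=2$ the bound $\exp(-q^2\log^3q)$ suffices.
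\end{example}

\section{Norms and reductions of matrices}

We now prepare the construction of the examples. Let $d\ge2$, and let $\X$ be $\R^d$ or $\Z^d$. Fix a smooth function $\phi\ge0$ with support in $(-1,1)^d$ such that
\[
  \sum_{x\in\Z^d}\phi(x-y)^2=1\qquad(y\in\R^d).
\]
Put $\mu=d3^d$, $\omega=8\mu+4$ and $r=3\omega+2d$. From now on, constants $C$ depend only on $d$ and $\phi$ unless stated otherwise.

\medskip\noindent\textit{Scales.}
Let $N_1$ be a large integer, depending only on $d$ and $\phi$, and let
\[
  N_{m+1}=\Bigl\lfloor\exp\frac{N_m^2}{400(m+d+2)}\Bigr\rfloor,\qquad Q_m=\omega N_m\qquad(m\ge1).
\]
A further large integer $Q_0$ will be chosen last. We treat two cases at once. In the \emph{quasiperiodic case}, $L_m$ is the continued fraction $[Q_m;Q_{m+1},\dots]$, so that $L_m=Q_m+1/L_{m+1}$. In the \emph{limit-periodic case}, $L_m=Q_m$. Put $\Lambda_0=1$ and
\[
  \Lambda_m=L_1\cdots L_m,\qquad\Theta_m=\Lambda_m^{m+d+1}\qquad(m\ge1).
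\]
By induction, $N_m\ge m+d+2$, $N_{m+1}\ge\lfloor e^{N_m/400}\rfloor\ge(\omega+1)N_m^2$ and $\Lambda_m\le N_m^2$. Consequently,
\begin{equation}\label{eq:Theta}
  \Theta_m\le\Theta_{m+1}\le e^{N_m^2/200}.
\end{equation}

\medskip\noindent\textit{Levels and symmetries.}
Level $0$ is the space $\X$, and each level $m\ge1$ is a copy of $\Z^d$. All objects depend on a phase $\theta\in\R^d$. We write $\theta_{m+1}=(-1)^m\Lambda_m\theta$ for $m\ge0$. The site $n$ of level $m+1$ will be represented near the point $\theta_{m+1}+L_mn$ of level $m$.

A \emph{symmetry of order $k$} consists of $\vartheta\in\R^d$ and $x_0,\dots,x_k\in\Z^d$ with
\begin{equation}\label{eq:sym}
  (-1)^m\Lambda_m\vartheta=x_m-L_mx_{m+1}\qquad(0\le m<k).
\end{equation}
It acts on objects of level $m\le k$ by shifting $\theta$ by $\vartheta$ and the sites by $x_m$. For instance, a matrix $A_\theta(x,x')$ is mapped to $A_{\theta+\vartheta}(x+x_m,x'+x_m)$. Condition \eqref{eq:sym} says that this is compatible with the points $\theta_{m+1}+L_mn$. A map is called \emph{equivariant} if it commutes with all symmetries that act on its arguments and values.

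\medskip\noindent\textit{Norms.}
We consider complex matrices $A_\theta(x,x')$ with entries smooth in $\theta$. Rows and columns are indexed by locally finite sets of sites with positions in $\R^d$; each set may be translated linearly with $\theta$. Given a norm on $\R^d$, let $\varrho_\theta(x,x')$ be the distance of the positions. Let $[A_\theta]$ be the supremum of all row sums and column sums of $|A_\theta(x,x')|e^{\varrho_\theta(x,x')}$, and put
\[
  \norm A=\sum_{\nu\in\N_0^d}\frac{\rho_{|\nu|}^{|\nu|}}{\nu!}\sup_\theta[\partial_\theta^\nu A_\theta],\qquad\rho_k=\frac{\sigma_k}{\Lambda_k}.
\]
Here $(\sigma_k)$ is a decreasing sequence in $(0,1]$ that depends only on $d$ and $\phi$. We require $\sigma_k^k\norm{\partial^\nu\phi}_\infty\le1$ for $|\nu|=k\ge1$. Finitely many further conditions of this kind will be imposed in Section~\ref{sec:base}.

These norms are complete and invariant under transposition and under the symmetries. They dominate the operator norm of every $A_\theta$, by Schur's test. Since $(\rho_k)$ decreases, the Leibniz rule and the triangle inequality give $\norm{AB}\le\norm A\norm B$. For matrices on a level $m\ge1$, the symbol $\norm\cdot$ refers to the distance $|x-x'|_1$. The word ``symmetric'' means $A^\top=A$.

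\begin{definition}
For $m\ge1$ let $\cF_m$ be the set of symmetric matrices $A$ on level $m$ with $\norm A<\Theta_m^3$ and with range at most $r$, that is, $A(x,x')=0$ for $|x-x'|_1>r$. An \emph{error map of level $m$} is a holomorphic equivariant map $B_m$ from $\cF_m$ to the symmetric matrices on level $m$ which maps real matrices to real ones and satisfies
\[
  \norm{B_m(A)}\le\Theta_m^{-13}\qquad(A\in\cF_m).
\]
\end{definition}

Note that $B_m(A)$ need not have finite range.

\medskip\noindent\textit{Reductions.}
Let $A$ be symmetric, let $F^\top F=1$, and put $P=1-FF^\top$. Assume that $PAP$ is invertible on the range of $P$, and let $R=PRP$ be its inverse. Put $\Psi=F-RAF$ and $T=F^\top A\Psi$. Then
\[
  A\Psi=FT,\qquad F^\top\Psi=1.
\]
We say that $A$ \emph{reduces to $T$ along $F$}, with \emph{partial inverse} $R$ and \emph{lift} $\Psi$. Thus $T$ is the Schur complement of $A$.

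\begin{lemma}\label{lem:reduce}
In this situation let $B$ be symmetric with $\norm R\norm B\le1/2$, and put $\tilde\Psi=(1+RB)^{-1}\Psi$. Then $\Psi^\top B\tilde\Psi$ is symmetric, $F^\top\tilde\Psi=1$, and
\[
  (A+B)\tilde\Psi=F\bigl(T+\Psi^\top B\tilde\Psi\bigr).
\]
\end{lemma}

\begin{proof}
The symmetry follows from the Neumann series. We have $\tilde\Psi=\Psi-RB\tilde\Psi$ and $F^\top R=0$, so $F^\top\tilde\Psi=1$. Moreover, $AR=P+FF^\top AR=1-F\Psi^\top$. Therefore $A\tilde\Psi=FT-B\tilde\Psi+F\Psi^\top B\tilde\Psi$.
\end{proof}

\section{Realization of matrices by potentials}\label{sec:base}

In this section we pass from level $0$ to level $1$. The first step shows that a matrix of range $r$ can be encoded in the diagonal of a nearest neighbour matrix.

\begin{lemma}\label{lem:graph}
There are $\ell\in\N$ and an $\ell$-periodic set $X$ with $\ell\Z^d\subseteq X\subseteq\Z^d$ that have the following property. Let $J$ be a symmetric matrix on $X$ whose entries lie in a compact subset of $(0,\infty)$ for $|x-x'|_1=1$ and vanish otherwise. Let $A$ be a bounded symmetric matrix on $\Z^d$ of range at most $r$. Then there is a diagonal matrix $p$ such that $J+p$ reduces to $A$ along $\delta_n\mapsto\delta_{\ell n}$.

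The partial inverse has bounded range. Its entries and those of $p$ are affine functions of nearby entries of $A$, with real coefficients that are smooth functions of nearby entries of $J$. The rule that defines them is $\ell$-periodic.
\end{lemma}

\begin{proof}
We regard symmetric matrices as weighted graphs with diagonal terms. We enlarge the graph in several steps, each applied to all translates at once. In each step the old matrix is the Schur complement of the new one, and the eliminated block is a direct sum of small invertible matrices. Schur complements can be iterated, and the block inversion formula then gives a partial inverse of bounded range.

(i) For each pair $e=\{n,n'\}$ with $0<|n-n'|_1\le r$ add two vertices $a_e,b_e$, and consider the quadratic form
\begin{multline*}
  \sum_e\Bigl(A(n,n')\xi(a_e)^2+2\xi(b_e)\bigl(\xi(a_e)-\xi(n)-\xi(n')\bigr)\Bigr)\\
  +\sum_n\Bigl(A(n,n)-\sum_{n'\ne n}A(n,n')\Bigr)\xi(n)^2.
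\end{multline*}
The blocks on $\{a_e,b_e\}$ have determinant $-1$. Eliminating them sets $\xi(a_e)=\xi(n)+\xi(n')$ and leaves the form of $A$. Now $A$ occurs only on the diagonal, and the edges form a fixed periodic graph with weights $\pm1$.

A diagonal entry at a retained vertex enters a Schur complement additively. From now on it is therefore enough to reproduce the edge weights; the diagonal at the old vertices can be corrected afterwards.

(ii) An edge of nonzero weight can be replaced by a path with $k\ge1$ interior vertices and arbitrarily prescribed weights $j_0,\dots,j_k>0$. Indeed, if $J_k$ is the Jacobi matrix on the interior vertices, with diagonal $c_1,\dots,c_k$, the resulting weight is $(-1)^kj_0\cdots j_k/\det J_k$. Put $c_i=j_{i-1}+j_i+1$ for $i\ge2$. Then $\det J_k$ is a nonconstant affine function of $c_1$, so $c_1$ can be chosen to give the required weight.

(iii) Subdivide every edge by (ii). Let $x$ have degree greater than $4$. Add vertices $a,b$ with zero diagonal entries, move two of the edges at $x$ to $a$, and add the term $2\xi(b)(\xi(a)-\xi(x))$ to the form. Eliminating $a$ and $b$ sets $\xi(a)=\xi(x)$ and restores the old form. The degree of $x$ has dropped by one, and $a,b$ have degrees $3$ and $2$. By repetition we make all degrees at most $4$.

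(iv) Draw the graph periodically in $\R^d$, with polygonal edges in general position. For $d\ge3$ there are no crossings. For $d=2$ there are finitely many per period. By (ii) we may assume that each of them occurs in a small disc, between two edges of weight $1$ whose endpoints have degree $2$. Remove these two edges. Join the four endpoints with weight $1$ to a new vertex with diagonal entry $-1$, and join cyclically consecutive endpoints with weight $-1$. Eliminating the new vertex adds the weight $1$ between any two of the endpoints, so exactly the two crossing edges are restored. The new graph is plane, with degrees at most $4$.

(v) Redraw the embedded graph periodically, using segments that are parallel to the axes and have rational endpoints, with the vertex $n=0$ at the origin. Dilate by twice a common denominator. The lattice points on the drawing then form a periodic set $X$ whose nearest neighbour graph is a subdivision of our graph, with at least one new vertex on each edge. Apply (ii) once more, with the weights given by $J$.
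\end{proof}

We now produce the matrix $J+p$ by widely separated potential wells. Let $g$ be the convolution kernel of $(-\Delta+E)^{-1}$ on $\X$, where $E=1$ on $\R^d$ and $E=(2d)^6-2d$ on $\Z^d$. Then $g>0$, and there is $\kappa>0$ such that
\begin{equation}\label{eq:green}
  g(x)\le Ce^{-\kappa|x|_2},\qquad g(x')\le Cg(x),\qquad g(ne_1)\ge C^{-1}e^{-6\kappa n/5}
\end{equation}
for $|x|_2,|x'|_2\ge1$, $|x-x'|_2\le1$ and $n\in\N$. On $\R^d$ this holds with $\kappa=1$, by the asymptotics of the Bessel kernel. On $\Z^d$ it holds with $\kappa=5\log(2d)$, because $g(x)$ is the sum of $(2d)^{-6(k+1)}$ over all walks of all lengths $k$ from $0$ to $x$.

\begin{proposition}\label{prop:base}
If $Q_0$ is large enough, there are an error map $B_1$ of level $1$ and, for real $A\in\cF_1$, bounded real potentials $V^A_\theta$ on $\X$ with the following properties.

\textup{(a)} $V^A_\theta(x)$ is smooth in $\theta$, and in $(\theta,x)$ if $\X=\R^d$. The map $A\mapsto V^A$ is equivariant and Lipschitz continuous with values in $L_\infty$.

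\textup{(b)} If $(A+B_1(A))_\theta$ has a nontrivial kernel in $\ell_2(\Z^d)$, then $-E$ is an eigenvalue of $-\Delta+V^A_\theta$.
\end{proposition}

\begin{proof}
(i) \textit{One well.} For $y\in\R^d$ define the following functions on $\X$:
\[
  \phi_y=\phi(\cdot-y),\qquad\psi_y=g*\phi_y^2>0,\qquad w_y=\phi_y\psi_y^{-1/2}.
\]
We also write $g$ for the convolution operator. The compact selfadjoint operator $K_y=w_ygw_y$ is positivity improving on $\{\phi_y>0\}$, and $K_y(w_y\psi_y)=w_y\psi_y$. Hence $1$ is its largest eigenvalue and is simple. Let $h_y$ be $w_y\psi_y$ divided by its $L_2$-norm. Let $R_y$ be the inverse of $K_y-1$ on $h_y^\perp$, with $R_yh_y=0$. Then $R_y+1$ acts only in the cube $y+(-1,1)^d$. All these objects are smooth in $y$ and covariant under integer translations, so their derivatives are bounded.

(ii) \textit{Many wells.} Let $s=L_0/\ell$, and place wells at the points $y(x)=\theta+sx$, $x\in X$. In this proof distances are measured by $|\cdot|_1/L_0$. Operators on $L_2(\R^d)$ are regarded as matrices whose entries are operators between the $L_2$-spaces of unit cubes. Put $t=g(\lfloor s\rfloor e_1)$ and
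\[
  w=\sum_xw_{y(x)},\qquad F\delta_x=h_{y(x)},\qquad G=\sum_{x\ne x'}w_{y(x)}\,g\,w_{y(x')}.
\]
The operator $\sum_xK_{y(x)}-1$ reduces to $0$ along $F$. The lift is $F$, and the partial inverse is $R=-1+\sum_x(R_{y(x)}+1)$. Let $tJ$ be the nearest neighbour part of $F^\top GF$. The functions $w_yh_y$ are nonnegative, with integrals bounded above and below. So by \eqref{eq:green} the nonzero entries of $J$ lie in $[C^{-1},C]$.

Derivatives in $\theta$ fall on the functions from (i), never on $g$. By \eqref{eq:green}, each derivative of
\[
  F,\quad R,\quad J,\quad e^{\kappa s}G,\quad e^{\sqrt2\kappa s}(F^\top GF-tJ)
\]
is therefore bounded in $[\,\cdot\,]$, uniformly in $\theta$ and in large $s$. The same is true of the coefficients in Lemma~\ref{lem:graph}, and of a fixed smooth function $\tilde\phi$ that is supported in $(-2,2)^d$ and equals $1$ on $[-1,1]^d$. We choose $(\sigma_k)$ so that $\sigma_k^k$ times each of these bounds of order $k\ge1$ is at most $1$. Then all these objects have norm at most $C$.

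(iii) \textit{Reduction.} In this step constants may also depend on $\Theta_1$, but not on $s$. For $A\in\cF_1$ let $p$ be given by Lemma~\ref{lem:graph}, so that $\norm p\le C$. Put $\tilde p=\sum_xp(x)\tilde\phi(\cdot-y(x))$ and
\[
  M=wgw-1+t\tilde p=\Bigl(\sum_xK_{y(x)}-1\Bigr)+(G+t\tilde p).
\]
We have $\norm{G+t\tilde p}\le Ce^{-\kappa s}$ and $F^\top\tilde pF=p$. Lemma~\ref{lem:reduce} yields $\tilde\Psi$ with $F^\top\tilde\Psi=1$ and
\[
  M\tilde\Psi=tF(J+p+B'),\qquad\norm{B'}\le Ct^{-1}e^{-\sqrt2\kappa s}\le Ce^{-\kappa s/5}.
\]
Now apply Lemma~\ref{lem:reduce} to the reduction of $J+p$ to $A$, with the perturbation $B'$. This replaces $A$ by $A+B_1(A)$, where $\norm{B_1(A)}\le Ce^{-\kappa s/5}$. For large $Q_0$ this is at most $\Theta_1^{-13}$, and $|t\tilde p|\le1/2$.

The map $B_1$ is given by convergent Neumann series, so it is holomorphic and preserves reality. A symmetry has $\vartheta=x_0-L_0x_1$. Replacing $(\theta,x)$ by $(\theta+\vartheta,x+\ell x_1)$ thus moves each well by the integer vector $x_0$. Hence the whole construction is equivariant.

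(iv) Put $V^A=-w^2/(1-t\tilde p)$. Then (a) is clear. By (iii), a nonzero vector in the kernel of $A+B_1(A)$ lifts to some $\varphi\ne0$ with $M\varphi=0$. Let $u=g*(w\varphi)$. Then $wu=(1-t\tilde p)\varphi$, so $u\ne0$ and $(-\Delta+E)u=w\varphi=-V^Au$. This proves (b).
\end{proof}

\section{Passage to the next scale}\label{sec:step}

Fix $m\ge1$, and write $N,L,\Theta$ for $N_m,L_m,\Theta_m$. Let $Z$ be the $d\times d$ matrix with columns $Ne_i-e_{i+1}$, where $e_{d+1}=e_1$. Then
\begin{equation}\label{eq:Z}
  (N-1)|y|_p\le|Zy|_p\le(N+1)|y|_p\qquad(p=1,\infty).
\end{equation}
The lattice $Z\Z^d$ has spacing about $N$. The next lemma provides a set of diameter about $N^2$ whose translates by this lattice overlap only boundedly. This is where $d\ge2$ is essential. For $d=2$ the set consists of two segments on the coordinate axes.

\begin{lemma}\label{lem:tree}
There is a set $\cT\subseteq\Z^d$ with $0\in\cT$, $\#\cT\le CN^d$ and the following properties.

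\textup{(a)} Each coset of $Z\Z^d$ contains at most $\mu$ points of $\cT$.

\textup{(b)} Each $z\in\cT\setminus\{0\}$ has a nearest neighbour $z^-\in\cT$ with $|z^-|_1=|z|_1-1$.

\textup{(c)} Each $b\in\Z^d$ with $|b|_1\le N^2$ can be written as $b=z-z'$, where $z,z'\in\cT$ and $|z|_1+|z'|_1=|b|_1$.
\end{lemma}

\begin{proof}
Let $\cT=\cT_1\cup\dots\cup\cT_d$, where the $\cT_i$ are the following subsets of $\Z^d\cap[-N^2,N^2]^d$:
\begin{align*}
  \cT_i&=\{z;\ z_j=0\ (j<i),\ z_j\in N\Z\ (i<j<d),\ z_d=0\}\qquad(i<d),\\
  \cT_d&=\{z;\ z_1=0,\ |z_j|\le N\ (1<j<d)\}.
\end{align*}

(a) Modulo $Z\Z^d$ we have $Ne_j\equiv e_{j+1}$. For $z\in\cT_i$ write $z_i=a+Na'$ with integers $|a|,|a'|\le N$. Then
\[
  z\equiv ae_i+a'e_{i+1}+\sum_{i<j<d}\frac{z_j}Ne_{j+1}\quad(i<d),\qquad
  z\equiv a'e_1+\sum_{1<j<d}z_je_j+ae_d\quad(i=d).
\]
In each case the unit vectors on the right are distinct. So we have an injective map from $\cT_i$ into $[-N,N]^d$ that preserves cosets. By \eqref{eq:Z}, this cube contains at most $3^d$ points of any coset. This proves (a) and the bound on $\#\cT$.

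(b) Decrease the modulus of the first nonzero coordinate by one. If $z\in\cT_d$, the result lies in $\cT_d$. If $z\in\cT_i$ with $i<d$, and this coordinate has index $j$, the result lies in $\cT_j$.

(c) Let $z_1=b_1$ and $z_d=0$. For $1<j<d$ let $z_j$ be $b_j$ rounded towards zero to a multiple of $N$. Then $z\in\cT_1$ and $z'=z-b\in\cT_d$, and the norms add up as claimed.
\end{proof}

The following proposition is the core of the construction. It says that if all matrices of range $r$ can be realized with a small error on level $m$, then the same is true on level $m+1$, with an error of order $e^{-cN^2}$.

\begin{proposition}\label{prop:step}
Let $B_m$ be an error map of level $m$, and put $\eps_m=e^{-N^2/4}$. Then there are an error map $B_{m+1}$ of level $m+1$ and a holomorphic equivariant map $\Phi_m\colon\cF_{m+1}\to\cF_m$, preserving reality, such that the following holds for all $A'\in\cF_{m+1}$ and $A=\Phi_m(A')$.

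\textup{(a)} $\norm A\le\Theta^3/10$ and $\norm{A-\Phi_m(0)}\le e^{-N^2/10}$.

\textup{(b)} At $\theta=0$ there are an isometry $F_m$ of $\ell_2(\Z^d)$ with $F_m\delta_0=\delta_0$ and an operator $\Psi_m$ such that $\Psi_m-F_m$ has operator norm at most $2^{-m-2}$ and
\[
  \bigl(A+B_m(A)\bigr)\Psi_m=\eps_mF_m\bigl(A'+B_{m+1}(A')\bigr).
\]
\end{proposition}

\begin{proof}
Since $N_1$ is large, a factor $\Theta$ or $N$ absorbs any constant $C$.

(i) \textit{Vertices.} We use \emph{terminals} $n\in\Z^d$, which are the sites of level $m+1$, and two copies of the set $Y=\Z^d\times\cT$. The terminal $n$ is placed at $\theta_{m+1}+Ln$. The vertex $(n,z)$ of copy $i\in\{1,2\}$ is placed at
\[
  \theta_{m+1}+LZ^{-1}(Zn+z)+2j(z,i)e_1.
\]
Here $j(z,i)\in\{1,\dots,2\mu\}$ is chosen to be injective as $i$ varies and $z$ runs through a coset of $Z\Z^d$. This is possible by Lemma~\ref{lem:tree}(a). By \eqref{eq:Z}, distinct points of $LZ^{-1}\Z^d$ have $\infty$-distance at least $\omega/2=4\mu+2$. Hence any two vertices have $\infty$-distance at least $2$.

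For a vertex $v$ at position $y_v$ let $U(x,v)=\phi(x-y_v)$, where $x$ is a site of level $m$. The columns of $U$ are normalized and have disjoint supports, so $U^\top U=1$. Let $F$ be the restriction of $U$ to the terminals. At $\theta=0$ we have $F\delta_0=\delta_0$.

Let $\norm\cdot_*$ be the matrix norm associated with
\[
  |y|_*:=|Zy|_1/L\le|y|_1.
\]
On level $m$ we have $\norm\cdot_*\le\norm\cdot$, and $\norm\cdot\le e^r\norm\cdot_*$ for matrices of range at most $r$. The terminals $n,n'$ have $*$-distance $|Z(n-n')|_1$. The $*$-distance of $(n,z)$ and $(n,z')$ differs from $|z-z'|_1$ by at most $4\mu$. Each $\theta$-derivative of $U$ produces a factor $\Lambda_m$, and $(\Lambda_m/\Lambda_k)^k\le\Lambda_m^m$ for all $k$. Therefore
\[
  \norm U_*\le C\Lambda_m^m\le\Theta.
\]

(ii) \textit{Wires.} Fix a choice of $z^-$ as in Lemma~\ref{lem:tree}(b). It turns $\cT$ into a tree with root $0$. Define $D$ on $\ell_2(Y)$ by
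\[
  (D\xi)(n,z)=\xi(n,z)-e^{-1}\xi(n,z^-)\quad(z\ne0),\qquad(D\xi)(n,0)=\xi(n,0),
\]
and let $\iota\delta_n=\delta_{(n,0)}$. The entry of $D^{-1}$ at $((n,z),(n,z'))$ is $e^{-|z-z'|_1}$ if $z'$ lies on the path from $z$ to the root. All other entries vanish. Hence
\[
  D^{-1}\iota\delta_n=\sum_{z\in\cT}e^{-|z|_1}\delta_{(n,z)},\qquad\norm{D^{-1}}_*\le C\#\cT\le\Theta,
\]
whichever copies of $Y$ carry the rows and the columns.

(iii) \textit{Couplings.} For a matrix on the terminals let $\Pi$ delete the entries with $|Z(n-n')|_1>N^2$. Let $T=\Pi T$ be symmetric, with $\norm T_*<\Theta^{-9}$, and put $\eta=\Theta^{-4}$. For each $b$ with $|b|_1\le N^2$ fix a decomposition $b=z-z'$ as in Lemma~\ref{lem:tree}(c). Using it for $b=Z(n'-n)$, put
\[
  K_0\bigl((n,z),(n',z')\bigr)=\eta^{-2}e^{|Z(n'-n)|_1}\,T(n,n'),
\]
and let all other entries of $K_0$ be zero. Let $K=(K_0+K_0^\top)/2$, on the first copy of $Y$. Since $Zn+z=Zn'+z'$, the matrix $K$ only joins vertices at distance at most $4\mu$. Since $|z|_1+|z'|_1=|b|_1$, we obtain
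\begin{equation}\label{eq:K}
  \eta^2(D^{-1}\iota)^\top K(D^{-1}\iota)=T,\qquad\norm K_*\le C\Theta^8\norm T_*\le1.
\end{equation}
On the terminals and the two copies of $Y$, in this order, define
\[
  G=\begin{pmatrix}0&0&-\eta\iota^\top\\0&K&D^\top\\-\eta\iota&D&0\end{pmatrix},
\]
and on level $m$ define
\[
  A(T)=UGU^\top+1-UU^\top.
\]
The matrix $G$ joins only vertices at $1$-distance at most $2\omega+4\mu\le3\omega$, and $\norm G_*\le C$. So $A(T)$ has range at most $r$, and $\norm{A(T)}\le C\Theta^2\le\Theta^3/10$. It depends affinely on $T$.

With $D^{-\top}=(D^{-1})^\top$, the lower right block of $G$ has the inverse
\[
  \begin{pmatrix}K&D^\top\\D&0\end{pmatrix}^{-1}=\begin{pmatrix}0&D^{-1}\\D^{-\top}&-D^{-\top}KD^{-1}\end{pmatrix}=:G'.
\]
By \eqref{eq:K}, $A(T)$ therefore reduces exactly to $T$ along $F$, with
\[
  R=U(0\oplus G')U^\top+1-UU^\top,\qquad
  \Psi=U\begin{pmatrix}1\\\eta D^{-1}\iota\\-\eta D^{-\top}KD^{-1}\iota\end{pmatrix}.
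\]
We have $\norm R_*\le\Theta^5$, $\norm{\Psi-F}_*\le C/\Theta$ and $\norm\Psi_*\le2\Theta$.

(iv) \textit{The error.} Apply Lemma~\ref{lem:reduce} in the norm $\norm\cdot_*$ with $B=B_m(A(T))$, for which $\norm B_*\le\Theta^{-13}$. We obtain
\begin{equation}\label{eq:inter}
  \bigl(A(T)+B_m(A(T))\bigr)\tilde\Psi=F\bigl(T+\cE(T)\bigr),
\end{equation}
where $\cE(T)=\Psi^\top B\tilde\Psi$ is symmetric and holomorphic in $T$, and
\[
  \norm{\cE(T)}_*\le8\Theta^{-11}\le\Theta^{-10},\qquad\norm{\tilde\Psi-F}_*\le C/\Theta\le2^{-m-2}.
\]
By Cauchy's estimate, $\cE$ has Lipschitz constant at most $2/\Theta$ on the ball $\norm T_*\le2\Theta^{-10}$.

(v) \textit{Cancellation.} Let $A'\in\cF_{m+1}$. Then $\Pi A'=A'$, and \eqref{eq:Theta} and \eqref{eq:Z} give
\begin{equation}\label{eq:small}
  \Theta^{10}\norm{\eps_mA'}_*\le\eps_me^{(N+1)r}\Theta_{m+1}^{13}\le e^{-N^2/8}.
\end{equation}
So the equation
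\[
  T=\eps_mA'-\Pi\cE(T)
\]
has a unique solution $T(A')$ in that ball, by the contraction principle. As a uniform limit of iterates, it is holomorphic in $A'$. Define
\[
  \Phi_m(A')=A(T(A')),\qquad B_{m+1}(A')=\eps_m^{-1}(1-\Pi)\cE(T(A')).
\]
Then $T+\cE(T)=\eps_m(A'+B_{m+1}(A'))$, and \eqref{eq:inter} gives (b). Moreover, $\norm{T(A')-T(0)}_*\le2\norm{\eps_mA'}_*$. Together with \eqref{eq:K} and \eqref{eq:small} this gives (a).

If $|Zn|_1>N^2$, then $|n|_1\le|Zn|_1/2\le|Zn|_1-N^2/2$. In the norm of level $m+1$ we therefore have
\[
  \norm{B_{m+1}(A')}\le\eps_m^{-1}e^{-N^2/2}\norm{\cE(T)}_*\le e^{-N^2/4}\le\Theta_{m+1}^{-13}.
\]
All steps preserve reality. By \eqref{eq:sym}, $U$ is invariant under the symmetries of order $m+1$, and the choices of $z^-$, $j(z,i)$ and $(z,z')$ are invariant under shifts of $n$. So $A(T)$ and $\cE(T)$ are equivariant. By uniqueness of the fixed point, so are $\Phi_m$ and $B_{m+1}$.
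\end{proof}

\section{Sharpness of the condition}

We can now prove the main result.

\begin{theorem}\label{thm:main}
Let $d\ge2$, and let $\X$ be $\R^d$ or $\Z^d$.

\textup{(a)} There are an irrational number $\alpha$ satisfying \eqref{eq:alpha} and a real $C^\infty$-function $f$ such that $-\Delta+V$ has an eigenvalue in $L_2(\X)$, where
\[
  V(x)=\begin{cases}f(\alpha x),\quad f\in C^\infty(\T^d),&\text{if }\X=\Z^d,\\
  f(x,\alpha x),\quad f\in C^\infty(\T^d\times\T^d),&\text{if }\X=\R^d.\end{cases}
\]

\textup{(b)} There are a bounded real potential $V$, integers $q_k\to\infty$ and $q_k$-periodic continuous potentials $V_k$ such that
\[
  \norm{V-V_k}_\infty\le\exp(-q_k^2/\log^2q_k)
\]
and $-\Delta+V$ has an eigenvalue in $L_2(\X)$.
\end{theorem}

\begin{proof}
We use the quasiperiodic scales for (a) and the limit-periodic ones for (b). Fix $Q_0$ and $B_1$ as in Proposition~\ref{prop:base}. Proposition~\ref{prop:step} then defines $\Phi_m$ and $B_{m+1}$ for all $m\ge1$.

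(i) \textit{The potential.} By Cauchy's estimate, $\Phi_m$ has Lipschitz constant at most $1$ on the ball $\norm{A'}\le\Theta_{m+1}^3/10$. It maps this ball into the corresponding ball of level $m$. By Proposition~\ref{prop:step}(a), the real matrices
\[
  A_m^{(k)}=\Phi_m\circ\dots\circ\Phi_k(0)
\]
converge as $k\to\infty$. Their limits satisfy
\begin{equation}\label{eq:conv}
  A_m=\Phi_m(A_{m+1}),\qquad\norm{A_1-A_1^{(k)}}\le e^{-N_k^2/10}.
\end{equation}
Let $V_\theta=V_\theta^{A_1}$, and let $V$ be this potential at $\theta=0$.

(ii) \textit{The eigenfunction.} Let $\theta=0$ and $M_m=A_m+B_m(A_m)$, so that $M_m\Psi_m=\eps_mF_mM_{m+1}$. Put $u_0=\delta_0$ and $u_k=\Psi_1\cdots\Psi_k\delta_0$. The products $\Psi_1\cdots\Psi_k$ have norm at most $e^{1/4}$, and $F_k\delta_0=\delta_0$. Hence
\[
  \norm{u_k-u_{k-1}}_2=\norm{\Psi_1\cdots\Psi_{k-1}(\Psi_k-F_k)\delta_0}_2\le e^{1/4}2^{-k-2}.
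\]
Thus $u_k\to u$ in $\ell_2(\Z^d)$, and $\norm{u-\delta_0}_2<1$. By \eqref{eq:Theta},
\[
  \norm{M_1u_k}_2=\eps_1\cdots\eps_k\norm{M_{k+1}\delta_0}_2\le2\eps_k\Theta_{k+1}^3\to0.
\]
So $M_1u=0$ and $u\ne0$. By Proposition~\ref{prop:base}(b), $-E$ is an eigenvalue of $-\Delta+V$.

(iii) \textit{The rate.} For large $k$ the definition of the scales gives
\[
  \Lambda_k\le CN_kN_{k-1}N_{k-2}^2,\qquad N_{k-1}^2\le Ck\log N_k,\qquad k\le N_{k-2}\le C\log\log N_k.
\]
Therefore $k\Lambda_k^2\le CN_k^2\log N_k(\log\log N_k)^6$. Since $N_k\le\Lambda_k$, it follows that for every $c>0$ and all large $k$
\begin{equation}\label{eq:rate}
  cN_k^2/k\ge q^2/\log^2q\qquad(3\le q\le L_0\Lambda_k).
\end{equation}

(iv) \textit{The quasiperiodic case.} Let $\alpha=1/L_0$. The denominator $q$ of the convergent $[0;Q_0,\dots,Q_k]$ satisfies
\[
  q\le L_0\Lambda_k,\qquad\dist(q\alpha,\Z)=\frac1{L_0\Lambda_{k+1}}\le\frac1{N_{k+1}}.
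\]
So \eqref{eq:alpha} follows from \eqref{eq:rate} and the definition of $N_{k+1}$.

Given $x_0,x_1\in\Z^d$, put $\vartheta=x_0-L_0x_1$ and $x_{m+2}=x_m-Q_mx_{m+1}$. Since $L_m=Q_m+1/L_{m+1}$,
\[
  -L_{m+1}(x_m-L_mx_{m+1})=x_{m+1}-L_{m+1}x_{m+2},
\]
so \eqref{eq:sym} holds for all $m$. The zero matrix is invariant under this symmetry. By equivariance, so are $A_1^{(k)}$, $A_1$ and $V_\theta$. This means that
\[
  V_{\theta+x_0-L_0x_1}(x+x_0)=V_\theta(x)\qquad(x_0,x_1\in\Z^d).
\]
On $\Z^d$ put $f(\xi)=V_{-L_0\xi}(0)$. On $\R^d$ put $f(\xi,\xi')=V_{\xi-L_0\xi'}(\xi)$. These functions are smooth and $1$-periodic, and $V$ has the form claimed in (a).

(v) \textit{The limit-periodic case.} Given $x_{k+1}\in\Z^d$, put $\vartheta=0$ and $x_m=L_mx_{m+1}$ for $m\le k$. This is a symmetry of order $k+1$, so it leaves $A_1^{(k)}$ invariant. The potential $V_k$ that belongs to $A_1^{(k)}$ at $\theta=0$ is therefore periodic, with period $q_k=L_0\Lambda_k$. The estimate in (b) follows, for large $k$, from \eqref{eq:conv}, \eqref{eq:rate} and Proposition~\ref{prop:base}(a).
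\end{proof}

The potentials in Theorem~\ref{thm:main} satisfy, along a sequence $q\to\infty$,
\[
  e^{Cq}\max_j\norm{V-V(\cdot+qe_j)}_\infty\to0\qquad\text{for every }C>0.
\]
This is the classical Gordon condition, in all directions and uniformly in space. In the plane the positive and negative results meet. For irrational $\alpha$ let
\[
  \gamma(\alpha)=\limsup_{q\to\infty}\frac{\log\log(1/\dist(q\alpha,\Z))}{\log q}.
\]

\begin{corollary}
Consider the potentials $f(\alpha x)$ on $\Z^2$ and $f(x,\alpha x)$ on $\R^2$, with real periodic $f$. If $\gamma(\alpha)>2$ and $f$ is H\"older continuous, then $H$ has no eigenvalues. On each of the two spaces there are $\alpha$ with $\gamma(\alpha)=2$ and $f\in C^\infty$ for which $H$ has an eigenvalue.
\end{corollary}

\begin{proof}
The first assertion follows from Example~\ref{ex:qp} on $\R^2$, and on $\Z^2$ from the result of \cite{GN17} quoted in the introduction. Theorem~\ref{thm:main}(a) gives an eigenvalue with $\gamma(\alpha)\ge2$, and equality holds by the first assertion.
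\end{proof}

\begin{remark}
(a) For $d\ge3$, cancelling all amplitudes up to the distance $S$ means solving about $(S/q)^d$ equations with $q^d$ parameters. This suggests that $2$ is the critical exponent on $\Z^d$ for every $d\ge2$. We have no proof of the corresponding improvement of \cite{GN17}.

(b) The one-dimensional theorem excludes eigenvalues for every phase, and our example has an eigenvalue for the phases on one dense orbit. We do not know whether the exponential condition excludes eigenvalues for almost every phase when $d\ge2$.
\end{remark}

\end{document}
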